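\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\CP{{\mathbb{CP}}}

\title{Slicing knots by crossing changes is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm computes the Gordian distance from a knot to the set of topologically slice knots. The same holds for the topological four-dimensional clasp number and for the Gordian metric on the topological concordance group. It is also undecidable whether a knot can be made topologically slice by changing positive crossings only, in any number. The obstruction comes from linking numbers in a tower of irregular covers.
\end{abstract}
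\maketitle

\section{Introduction}

In the Gordian graph $G$, two knot types are adjacent when they differ by one crossing change. This graph contains lattices of every rank quasi-isometrically~\cite{GG} and has one end~\cite{Mil}. Baader and Kjuchukova showed that the knots whose groups surject to large symmetric groups, with meridians going to transpositions, span 1-dense isometric subgraphs of $G$~\cite{BK}. They proposed to obstruct crossing changes by following colorings along a path in $G$ and comparing linking numbers in the associated irregular covers. The problem behind this proposal is how to determine distances in $G$ at all; see~\cite{La} for the case of the unknotting number. In this note we use colorings and linking numbers in irregular covers to show that a standard distance function on $G$ cannot be determined by any algorithm.

Throughout, 4-manifolds are topological and surfaces are locally flat. In particular, \emph{slice} means topologically slice. The slicing number $u_s(K)$ is the distance in $G$ from $K$ to the set of slice knots~\cite{Li}. Identifying concordant knots turns $G$ into a graph whose path metric $d_{\mathcal C}$ is the Gordian metric on the concordance group~\cite{OS,JLM}. The clasp number $c_4(K)$ is the least number of double points of an immersed disc in the 4-ball with boundary $K$. Keeping track of the signs of crossing changes leads to the order on knots of Cochran and Gompf~\cite{CGo}, and to knots that are \emph{H-slice} in $\#^m\CP^2$, meaning that they bound a null-homologous embedded disc in the complement of an open ball~\cite{CHH,KMRS}.

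\begin{theorem}\label{main}
There is an integer $k$ such that none of the following properties of a knot $K\subset S^3$, given by a diagram, can be decided by an algorithm:
\begin{enumerate}
\item $u_s(K)\leq k$,
\item $d_{\mathcal C}(K,\bigcirc)\leq k$,
\item $c_4(K)\leq k$,
\item $K$ is H-slice in $\#^k\CP^2$,
\item $K$ is H-slice in $\#^m\CP^2$ for some $m$,
\item some sequence of changes of positive crossings into negative ones turns $K$ into a slice knot.
\end{enumerate}
\end{theorem}

All six statements come from one family of knots. Let $M_K$ be the 0-surgery along $K$. A \emph{filling} of $K$ is a compact connected oriented 4-manifold $Z$ with boundary $M_K$ such that $H_1(M_K)\to H_1(Z)$ is an isomorphism. Its intersection form is non-degenerate, and we write $b_2(Z)=b^+(Z)+b^-(Z)$. Blowing up the double points of an immersed disc, with suitable signs, produces a null-homologous embedded disc~\cite{CL}, whose exterior is a filling. Hence
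$$\min_Z b_2(Z)\leq c_4(K)\leq d_{\mathcal C}(K,\bigcirc)\leq u_s(K).$$
In the same way, a knot that becomes slice after $m$ changes from positive to negative is H-slice in $\#^m\CP^2$, and a knot that is H-slice in $\#^m\CP^2$ has a filling with $b^-=0$.

Fix disjoint recursively enumerable sets $S_0,S_1$ of positive integers that are recursively inseparable: no decidable set contains $S_0$ and avoids $S_1$. Theorem~\ref{main} is a consequence of the following.

\begin{theorem}\label{family}
There are an integer $k$ and a computable sequence of knot diagrams $K_1,K_2,\ldots$ with these properties.
\begin{enumerate}
\item If $n\in S_0$, then $K_n$ becomes slice after $k$ crossing changes from positive to negative.
\item If $n\in S_1$, then every filling $Z$ of $K_n$ has $b^-(Z)>0$ and $b_2(Z)>k$.
\end{enumerate}
\end{theorem}

Undecidability is familiar for 4-manifolds, whose fundamental groups can be prescribed. Knot groups have solvable word problem, and the decidability of sliceness is open~\cite{Ma}. Here we prescribe the group of one filling $Z_0$ of a knot. We then tie copies of a knot with large signature along curves in its complement. By the satellite method of Cochran, Orr and Teichner~\cite{COT}, these curves must be trivial under all colorings that extend over a definite filling. By a theorem of Cochran, Friedl and Teichner~\cite{CFT}, the operation does no harm if the curves are null-homotopic.

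The difficulty is that another filling need not have the same group as $Z_0$. The new ingredient is a rigidity statement, Proposition~\ref{extend}. We build $Z_0$ so that a whole tower of its finite covers is positive definite. Linking numbers in these covers then force a tower of finite quotients of $\pi_1(Z_0)$ to be visible in \emph{every} positive definite filling.

Section~2 contains the group theory, and Sections~3 and~4 prove the two parts of Theorem~\ref{family}. The final section describes what remains open.

\section{Quotients of the trefoil group}

We fix the prime $p=5$, and write $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$. For a group $H$, let $D_0H=H$ and let $D_{i+1}H$ be the kernel of
$$D_iH\longrightarrow \big(H_1(D_iH;\Z)/\text{torsion}\big)\otimes\F_p.$$
This is the series of Koberda and Suciu~\cite{KS}. It is respected by homomorphisms and commutes with finite direct products. Its terms have finite index if $H$ is finitely generated, and their intersection is trivial if $H$ is free or free abelian.

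Let $B=\langle \sigma_1,\sigma_2 \mid \sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2\rangle$ be the trefoil group, with meridian $\mu=\sigma_1$ and central element $\zeta=(\sigma_1\sigma_2)^3$. Its derived subgroups are $B',B'',B'''$.

\begin{proposition}\label{group}
There are elements $a_1,\ldots,a_k\in B'''$, with normal closure $R$, and a computable sequence of words $w_n\in B$, such that the following holds for $e_n=[[w_n,\mu],\mu]$ and $\Delta=B'/R$.
\begin{enumerate}
\item[(a)] The $k$ relations $[[a_j,\mu],\mu]=1$ imply $[[a,\mu],\mu]=1$ for all $a\in R$.
\item[(b)] If $n\in S_0$, then $w_n\in R$.
\item[(c)] If $n\in S_1$, then the image of $e_n$ in $\Delta$ is not in $\bigcap_i D_i\Delta$.
\end{enumerate}
\end{proposition}

Property (a) is needed because a double point of a disc only makes two meridians commute. The proof has four steps. The first two adapt classical arguments; compare~\cite{Gu,Sl,Kh} and~\cite{Mih}.

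\smallskip
\noindent
1) \emph{There are a finitely presented group $\Pi$ and computable words $u_n$ such that $u_n=1$ for $n\in S_0$, while $u_n$ survives in a finite $p$-group quotient of $\Pi$ for $n\in S_1$.}

Take a deterministic Turing machine that halts in the state $q_i$ on the input $n$ exactly when $n\in S_i$. In Post's encoding~\cite{Po}, a configuration is a word with one state letter and two end markers. The program is a finite set of rules $\ell\to r$ between non-empty words, with $|\ell|\leq |r|$. A rule, applied in either direction, takes configurations to configurations. In the forward direction at most one rule applies to a configuration, and none applies in a halting state.

Let $A$ be the free associative $\F_p$-algebra on the letters, modulo the relations $\ell=r$ and $q_0=0$. Let $I\subset A$ be the ideal generated by the letters, and let $b_n$ be the initial configuration with input $n$. If $n\in S_0$, then $b_n=0$ in $A$. If $n\in S_1$, then all words equivalent to $b_n$ under the rules lead to the same final configuration. So they do not contain $q_0$, and their length is at most some $m$. The linear form that takes the value 1 on these words and 0 on all others descends to $A/I^{m+1}$. Hence $b_n\neq 0$ in this finite ring.

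The Steinberg group $\mathrm{St}_4$ of a finitely presented ring is finitely presented~\cite{KM}. Therefore so is the kernel $\Pi$ of $\mathrm{St}_4(A)\to \mathrm{SL}_4(A/I)=\mathrm{SL}_4(\F_p)$. Let $u_n$ be the Steinberg generator $x_{12}(b_n)$. The commutator relations of $\mathrm{St}_4(A)$ and Schreier rewriting express it as a word in the generators of $\Pi$. It is trivial for $n\in S_0$. For $n\in S_1$ it survives in the finite $p$-group of matrices over $A/I^{m+1}$ that are congruent to the identity modulo $I$.

\smallskip
\noindent
2) \emph{There are a finitely presented group $\Xi$, all of whose relators are commutators, and computable commutators $v_n$ with the following property. If $n\in S_0$, then $v_n=1$. If $n\in S_1$, then $v_n$ survives in a group $\Theta_0$ with $\bigcap_i D_i\Theta_0=1$.}

Write $\Pi$ as a quotient of a finitely generated free group $F$. The pairs in $F\times F$ whose entries agree in $\Pi$ form a subgroup generated by finitely many elements $h$: the diagonal generators and the pairs $(r,1)$, where $r$ is a relator. Put
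$$\Xi=\langle F\times F,\ s \mid [s,h]=1 \text{ for these } h\rangle,\qquad v_n=[s,(u_n,1)].$$
Then $v_n=1$ for $n\in S_0$. For $n\in S_1$, let $P$ be a finite $p$-group quotient of $\Pi$ in which $u_n$ survives. Let $\Theta_0=\Z[P]\rtimes(F\times F)$, where the two factors act by left and right multiplication. Sending $s$ to the basis element $1\in P$ defines a homomorphism $\Xi\to\Theta_0$ under which $v_n$ survives. For large $i$ the group $D_iF$ dies in $P$, so that $D_i\Theta_0\subset \Z[P]\times D_iF\times D_iF$. It follows that $\bigcap_i D_i\Theta_0=1$.

\smallskip
\noindent
3) \emph{Construction of $R$ and $w_n$.}

Let $\mathcal L\subset\C$ be the hexagonal lattice $\Z[e^{i\pi/3}]$. The group $B/\langle\zeta\rangle=\mathrm{PSL}_2(\Z)$ maps onto the $(2,3,6)$ triangle group, which consists of the orientation preserving isometries of $(\C,\mathcal L)$. This identifies $B''$ with $\pi_1(\C\setminus\mathcal L)$ and $B'/B''$ with the translation group $\mathcal L$. Conjugation by an element of $B$ permutes the conjugacy classes of loops around the lattice points by the corresponding isometry.

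Let $\xi_1,\ldots,\xi_d$ be the generators of $\Xi$. The points $\omega_i=2^i$, for $0\leq i\leq d+1$, have pairwise distinct mutual distances. Choose $l$ so large that $p^l>2^{d+3}$. Then these distances remain the same on the torus $T=\C/p^l\mathcal L$, and they are smaller than its injectivity radius. The kernel $B_1$ of $B'\to\mathcal L/p^l\mathcal L$ is normal in $B$. It is the fundamental group of $T$ minus all lattice points, so it maps onto the free group $\pi_1(T\setminus\{\omega_0,\ldots,\omega_{d+1}\})$. Choose loops $c_0,\ldots,c_d\in B''$ around $\omega_0,\ldots,\omega_d$ that map to part of a basis of this free group, and put
$$X_i=[c_i,c_0]\in B''',\qquad 1\leq i\leq d.$$
Let $R$ be the normal closure in $B$ of the words $r(X_1,\ldots,X_d)$, where $r$ runs over the relators of $\Xi$. Let $w_n=v_n(X_1,\ldots,X_d)$. Property (b) is clear.

For (c), let $n\in S_1$, and write $\xi_i$ also for the image of $\xi_i$ in $\Theta_0$. We use a wreath product, as in~\cite{NN}. Let $\Theta=\Theta_0^{\Z/p^l}\rtimes\langle\tau\rangle$, where $\tau$ has infinite order and $f^\tau(j)=f(j+1)$. Since $D_l\Theta$ lies in $\Theta_0^{\Z/p^l}\times\langle\tau^{p^l}\rangle$, we have $\bigcap_iD_i\Theta=1$. Let $f_i$ be the function with value $\xi_i$ at $1,\ldots,i$ and value 1 elsewhere. There is a homomorphism
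$$\kappa\colon B_1\longrightarrow\pi_1(T\setminus\{\omega_0,\ldots,\omega_{d+1}\})\longrightarrow\Theta,\qquad c_0\mapsto\tau,\quad c_i\mapsto f_i.$$
The function $\kappa(X_i)$ has value $\xi_i$ at $0$, value $\xi_i^{-1}$ at $i$, and value 1 elsewhere. So if $v$ is a commutator word, then $\kappa(v(X))$ has value $v(\xi)$ at $0$ and value 1 elsewhere. Hence $\kappa$ kills the $r(X)$, and $\kappa(w_n)\neq 1$.

An element $g\in B$ outside $B_1\times\langle\zeta\rangle$ acts on $T$ by a non-trivial orientation preserving isometry. If $\kappa(X_i^g)\neq 1$, then this isometry takes both $\omega_0$ and $\omega_i$ into $\{\omega_0,\ldots,\omega_{d+1}\}$, so it preserves the pair $\{\omega_0,\omega_i\}$. If this happened for two values of $i$, the isometry would fix $\omega_0$ and $\omega_i$ and be trivial. Thus the $\kappa(X_i^g)$ generate a cyclic group, and $\kappa$ kills all $r(X)^g$ as well as $w_n^g$. We conclude that $\kappa(R)=1$. Moreover, $\mu$ and $\mu^2$ lie outside $B_1\times\langle\zeta\rangle$, and
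$$e_n=(w_n^\mu)^{-1}\,w_n\,(w_n^\mu)^{-1}\,w_n^{\mu^2},$$
so $\kappa(e_n)=\kappa(w_n)\neq 1$. Finally, $D_l\Delta\subset B_1/R$, so $\kappa$ maps $D_{l+i}\Delta$ into $D_i\Theta$. This proves (c).

\smallskip
\noindent
4) \emph{Choice of the $a_j$.}

Let $\bar B$ be the quotient of $B$ by the relations $[[a,\mu],\mu]=1$ for all $a\in R$, and let $\bar R$ be the image of $R$. It suffices to show that $\bar B$ is finitely presented. Then finitely many of these relations imply the rest, and we take for $a_1,\ldots,a_k$ the corresponding elements $a$ together with the $r(X)$.

Let $m$ be a conjugate of $\mu$. The elements $[a,m]$ with $a\in\bar R$ generate a normal subgroup $R_m$ of $\bar R$, since $[ab,m]=[a,m]^b[b,m]$. It is centralized by $m$, hence by each $m^a$, hence by each $[a,m]=(m^a)^{-1}m$. So $R_m$ is abelian, and $R_*=R_{\sigma_1}R_{\sigma_2}$ is nilpotent by Fitting's theorem. For $a\in\bar R$ we have $a^{\sigma_i^{\pm1}}=a[a,\sigma_i]^{\pm1}$. Thus $R_*$ is normal in $\bar B$ and equals $[\bar R,\bar B]$, the normal closure of the finitely many elements $[r(X),\sigma_i]$.

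The abelianization of $R_*$ is therefore a finitely generated module over the Hecke algebra $\Z[B]/((\sigma_1-1)^2,(\sigma_2-1)^2)$. This algebra is spanned over $\Z$ by $1,\sigma_1,\sigma_2,\sigma_1\sigma_2,\sigma_2\sigma_1,\sigma_1\sigma_2\sigma_1$. So the nilpotent group $R_*$ is finitely generated, hence finitely presented. The group $\bar R/R_*$ is finitely generated abelian, and $\bar B/\bar R=B/R$ is finitely presented. Hence $\bar B$ is finitely presented. This concludes the proof of Proposition~\ref{group}.

\smallskip
We now enlarge $B$ by $k+1$ Baumslag--Solitar groups. Their role will be to force all double points to have the same sign. Put $m_0=\sigma_2$, introduce generators $m_1,\ldots,m_{k+1}$, and write $z_l=m_l\mu^{-1}$ for $l\geq 1$. With $g_0=\mu m_0$ and $g_l=z_l^p$, let
$$\widetilde B=\langle \mu,m_0,\ldots,m_{k+1}\mid m_i=g_i\mu g_i^{-1},\ 0\leq i\leq k+1\rangle.$$
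The first relation is the braid relation, and the others say $\mu z_l^p\mu^{-1}=z_l^{p-1}$. Define
$$\widehat\Gamma=\widetilde B/\langle\!\langle\,[[a_j,\mu],\mu]\,\rangle\!\rangle,\qquad \Gamma=\widetilde B/\langle\!\langle\,[a_j,\mu]\,\rangle\!\rangle,$$
where $j=1,\ldots,k$. There are surjections $\widehat\Gamma\to\Gamma\to B/R$, the second of which kills the $z_l$.

By a \emph{coloring} of a group with abelianization $\Z$ we mean a homomorphism $\psi$ to a countable group $H$, together with a map $H\to\Z$ whose composition with $\psi$ is the abelianization. We call the coloring \emph{finite} if the kernel of $H\to\Z$ is a finite $p$-group, and \emph{rational} if this kernel is torsion-free abelian. We consider only these two kinds.

\begin{lemma}\label{factor}
Every coloring $\psi$ of $\widehat\Gamma$ factors through $\Gamma$. Finite colorings kill all $z_l$.
\end{lemma}

\begin{proof}
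A rational coloring has metabelian image, so it kills the $a_j$. Let $\psi$ be finite. Then $\psi(z_l)$ has $p$-power order, and its $p$-th and $(p-1)$-st powers are conjugate, so it is trivial. For $a\in R$, Proposition~\ref{group}(a) gives $a^{\mu^m}=a[a,\mu]^m$ in $\widehat\Gamma$. Hence $\mu$ acts on the finite $p$-group $\psi(R)$ with $p$-power order. As $\psi(B')$ is a $p$-group, $B$ acts on $\psi(R)$ through a finite $p$-group. Nilpotent quotients of a knot group are cyclic, so $\mu^6$ acts like $\zeta$, that is, trivially. Since $p$ is prime to 6, $\mu$ acts trivially.
\end{proof}

\section{Constructing knots with definite fillings}

In this section we construct the knots $K_n$ and prove the first part of Theorem~\ref{family}. We begin with a filling $Z_0$ whose group is $\Gamma$, given by a handle diagram.

Take a dotted unlink $O,O_0,\ldots,O_{k+1}$ with meridians $\mu,m_0,\ldots,m_{k+1}$. Its complement contains a product $\Sigma\times[0,1]$, where $\Sigma$ is a disc with one hole for each dotted circle, and each circle passes vertically through its hole. An arc with ends on the dotted circles determines a disc, made of two small meridian discs joined by a thin band along the arc. Choose disjoint arcs $\beta_i$ from $O$ to $O_i$ and $\alpha_j$ from $O$ to $O$, such that the boundaries $L_i$ and $C_j$ of their discs lie in $\Sigma\times[0,1]$ and represent the words
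$$m_i^{-1}g_i\mu g_i^{-1}\qquad\text{and}\qquad [a_j,\mu]=(\mu^{a_j})^{-1}\mu.$$
Here $a_j$ is written as a word in the third derived subgroup of the free group on $\mu,m_0$. In the projection to $\Sigma$, each band lies flat except for one half twist, and the small circles around each hole are concentric. Thus every crossing involves a band.

Attach 2-handles along the $L_i$ with a framing $\nu$ to be chosen below, and call the result $X$. Once $O$ is erased, each $L_i$ is a meridian of $O_i$, and the handles cancel. Therefore $O$ becomes a slice knot $K_*$, and $X$ is the exterior of a slice disc for it, with group $\widetilde B$. The discs bounded by the $C_j$ miss all $O_i$ and $L_i$, and each meets $K_*$ in two points of opposite sign. Attach 2-handles to $X$ along the $C_j$ with framing $+1$. The result $Z_0$ is a positive definite filling with $b_2=k$ and $\pi_1=\Gamma$. It fills a knot $K_0$ that turns into $K_*$ after $k$ crossing changes from positive to negative. We write $M_0=\partial Z_0$.

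We need the intersection form of $Z_0$ with coefficients in an arbitrary unitary representation of $\Gamma$ on a Hilbert space. A 2-chain $x=(x_L,x_C)$ assigns to each attaching circle $c$ a parallel section $x_c$ along $c$. We write $|x|^2=\sum_c|x_c|^2$. There are no 3-handles, so the second homology is the space of cycles. The self-intersection $Q(x)$ of a cycle is the linking number of the twisted 1-cycle $\sum x_c\, c$ with its framed push-off. This 1-cycle bounds the vertical annuli hanging down to $\Sigma\times\{0\}$, completed by a 2-chain in $\Sigma\times\{0\}$. Hence
$$Q(x)=\sum_c\big(\mathrm{fr}(c)-\mathrm{wr}(c)\big)|x_c|^2+\sum_{\text{crossings}}\pm\,\mathrm{Re}\,\langle x_{\text{over}},x_{\text{under}}\rangle,$$
where fr is the framing, wr is the writhe, and the signs are those of the crossings.

Let $x_j$ be the value of the section along $C_j$ on one edge of its band, at the start of $\alpha_j$. On the other edge the value is $\mu x_j$, for a suitable choice of the edge and of a path to the base point. The two edges run in opposite directions. So the band contributes to the formula like a single strand with the section
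$$y_j=(1-\mu)x_j.$$
The half twist, together with the writhe of $C_j$, contributes $\pm\frac12|y_j|^2$. Every other crossing among the $C_j$ belongs to a pair in which a strand crosses both edges of a band. It follows that
$$Q(x)=|x_C|^2+\nu|x_L|^2+E(x),\qquad |E(x)|\leq c\,(|x_L|+|y|)\,|x|,$$
where $y=(y_1,\ldots,y_k)$, and the constant $c$ depends only on the diagram, not on $\nu$ or on the representation.

Next we modify each arc $\alpha_j$ near its start, without changing its homotopy class, and keeping its band flat. A curl changes $Q$ by $\pm|y_j|^2$. We can also push a finger of $\alpha_j$ around a loop representing $z_l$ and clasp it with $\alpha_j$. All new crossings except the two at the clasp cancel in pairs, so this changes $Q$ by $\pm 2\,\mathrm{Re}\langle z_ly_j,y_j\rangle$. A positive clasp and two negative curls therefore contribute $-|(1-z_l)y_j|^2$. We perform this combination $\nu'$ times for each $j$ and $l$, and add $\nu$ positive curls to each $\alpha_j$. From now on $Z_0$ and $K_0$ refer to the modified diagram, for which
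\begin{equation}\label{form}
Q(x)=|x_C|^2+\nu\big(|x_L|^2+|y|^2\big)-\nu'\sum_{j,l}|(1-z_l)y_j|^2+E(x).
\end{equation}

Before choosing $\nu$ and $\nu'$, we recall three facts on the Cheeger--Gromov invariant $\rho(M,\psi)$. When $\psi$ extends over a 4-manifold $Z$ with boundary $M$, this invariant is the difference $\sigma^{(2)}(Z,\psi)-\sigma(Z)$ between the $L^2$-signature and the ordinary signature; see~\cite{Ch}.

\smallskip
\noindent
(R1) If $Z$ is a filling with boundary $M$ and $\psi$ is a coloring of $\pi_1(Z)$, then $b_2^{(2)}(Z,\psi)=b_2(Z)$, and all other $L^2$-Betti numbers of $Z$ and $M$ vanish. In particular,
$$-2b^+(Z)\leq\rho(M,\psi)\leq 2b^-(Z).$$
Indeed, for the groups $H$ under consideration, a finite pair whose $\F_p$-homology vanishes in degrees at most one has vanishing $L^2$-Betti numbers in these degrees \cite[Theorem~6.6 and Lemma~6.8]{CO}. Apply this to $(Z,\text{meridian})$, $(M,\text{meridian})$ and $(Z,M)$, and use duality and $\chi(Z)=b_2(Z)$.

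\smallskip
\noindent
(R2) There is a constant $C$ with $|\rho(M_0,\psi)|\leq C$ for all homomorphisms $\psi$ defined on $\pi_1(M_0)$~\cite{CGr}.

\smallskip
\noindent
(R3) Let $\eta_0,\ldots,\eta_r$ be an unlink in the complement of $K_0$. \emph{Infection} by a knot $J$ replaces a neighborhood of each $\eta_i$ by the exterior of $J$, matching the meridian of $J$ with the longitude of $\eta_i$ and vice versa. This gives a new knot $K\subset S^3$ and a degree one map $M_K\to M_0$. If $\psi$ is abelian on each copy of the group of $J$, then it is pulled back from a homomorphism $\psi_0$ on $\pi_1(M_0)$, and
$$\rho(M_K,\psi)=\rho(M_0,\psi_0)+\sum_i\rho_i.$$
Here $\rho_i$ is the average of the Levine--Tristram signature of $J$ over the $d$-th roots of unity if $\psi(\eta_i)$ has order $d$, and over the circle if this order is infinite \cite[Lemma~2.3]{CHL}, \cite{CO}.

\begin{lemma}\label{positive}
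The integers $\nu$ and $\nu'$ can be chosen so that the following holds.
\begin{enumerate}
\item[(a)] The form $Q$ is positive definite for every unitary representation in which all $z_l$ act trivially. In particular, $\rho(M_0,\psi)=0$ for every finite coloring $\psi$ of $\Gamma$.
\item[(b)] If $\psi$ is a rational coloring of $\Gamma$ with $\psi(z_l)\neq 1$ for some $l$, then $\rho(M_0,\psi)<-2(k-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|E(x)|\leq\frac12|x|^2+c^2(|x_L|^2+|y|^2)$. Take $\nu\geq c^2+1$. If the $z_l$ act trivially, then \eqref{form} gives $Q(x)\geq\frac12|x|^2$. By Lemma~\ref{factor} this applies to the representation $\ell^2H$ of a finite coloring. With (R1) we get $\sigma^{(2)}(Z_0,\psi)=k=\sigma(Z_0)$, which proves (a).

In (b) we again use $\ell^2H$. The group $H$ is metabelian and the words $[a_j,\mu]$ lie in the third derived subgroup of the free group. So their Fox derivatives vanish in $\Z[H]$, and every chain with $x_L=0$ is a cycle. For such a chain,
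$$Q(x)\leq(1+4\nu+2c)|x|^2-\nu'\sum_j|(1-z_l)(1-\mu)x_j|^2.$$
The elements $\psi(\mu)$ and $\psi(z_l)$ have infinite order, so their spectral measures are the Haar measure of the circle. Let $V_\mu$ and $V_z$ be their spectral subspaces for the set $\{t: |1-t|\geq\varepsilon\}$. Choose $\varepsilon>0$, depending only on $k$, so that both have von Neumann codimension less than $1/(2k)$. Then $V=V_\mu\cap(1-\mu)^{-1}V_z$ has dimension greater than $1-1/k$, and $|(1-z_l)(1-\mu)v|\geq\varepsilon^2|v|$ for $v\in V$. Take $\nu'>(1+4\nu+2c)/\varepsilon^4$. Then $Q$ is negative definite on $V^k$, whose dimension exceeds $k-1$. Since $b_2^{(2)}(Z_0,\psi)=k$, we obtain $\sigma^{(2)}(Z_0,\psi)<k-2(k-1)$, which is (b).
\end{proof}

Thicken the discs bounded by the $C_j$ to balls, and let $\Omega$ be the complement of these balls and the knot. It is common to $K_*$ and $K_0$. On the boundary of the $j$-th ball, let $\delta_j$ be the curve bounding a disc that separates the two strands of $K_0$ in that ball. The group of $K_0$ is the quotient of $\pi_1(\Omega)$ by the $\delta_j$. Gluing together the tangles of $K_*$ and $K_0$ in the $j$-th ball gives a Hopf link. So, in the group of $K_*$, killing $\delta_j$ amounts to making the meridians of the two strands commute. In $\pi_1(X)=\widetilde B$ this is the relation $[[a_j,\mu],\mu]=1$. We obtain a surjection
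$$\pi_1(S^3\setminus K_0)\longrightarrow\widehat\Gamma,$$
whose composition with $\widehat\Gamma\to\Gamma$ is induced by the inclusion into $Z_0$.

Both groups are finitely presented, so the kernel is normally generated by finitely many curves $\eta_1,\ldots,\eta_r$. Given $n$, let $\eta_0$ be a curve that maps to $e_n$. All these curves have linking number zero with $K_0$. After changing crossings among them, they form an unlink. Let $J$ be a connected sum of more than $C+2k$ equal trefoils, with the chirality that makes the numbers $\rho_i$ in (R3) non-negative. The signature function of a trefoil has absolute value 2 on the arc $|\arg t|>\pi/3$. Hence
\begin{equation}\label{large}
\rho_i>C+2k\quad\text{if $\psi(\eta_i)$ has infinite order or order $p^m>1$.}
\end{equation}
We define $K_n$ to be the result of infecting $K_0$ by $J$ along $\eta_0,\ldots,\eta_r$. The construction uses only the word $e_n$ and finitely many fixed data, so a diagram of $K_n$ can be computed from $n$.

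Now suppose $n\in S_0$. By Proposition~\ref{group}(a) and (b), all $\eta_i$ are trivial in $\widehat\Gamma$. Place them in $\Omega$. Their classes in $\pi_1(X)$ are then products of conjugates of the $\delta_j^{\pm1}$, and $\pi_1(\Omega)\to\pi_1(X)$ is onto. Band sums with parallel copies of the $\delta_j$ therefore turn them into curves $\eta_i'\subset \Omega$ that are null-homotopic in $X$. These parallel copies bound disjoint discs inside the balls, disjoint from $K_0$. So the links $K_0\cup\eta$ and $K_0\cup\eta'$ are isotopic, and $K_n$ is also the infection of $K_0$ along $\eta'$.

Changing the $k$ crossings inside the balls now turns $K_n$ into the infection of $K_*$ along $\eta'$. By \cite[Theorem~1.5]{CFT}, applied to a split string link, infecting a slice knot by arbitrary knots gives a slice knot, provided that the infection curves are null-homotopic in the exterior of a slice disc. This proves the first part of Theorem~\ref{family}.

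\section{Extending colorings over definite fillings}

Let $Z$ be a filling of $K_n$ and let $M=\partial Z$. We write $f\colon\pi_1(M)\to\pi_1(Z)$ for the map induced by the inclusion, which need not be surjective. We write $q$ for the surjection
$$\pi_1(M)\longrightarrow\pi_1(M_0)\longrightarrow\Gamma\longrightarrow B/R.$$
The strategy is as follows. If $b^-(Z)\leq k$, then the $\eta_i$ die under all colorings of $\pi_1(Z)$. If $b_2(Z)\leq k$, then $Z$ is positive definite. If $Z$ is positive definite and $n\in S_1$, then some coloring detects $\eta_0$.

\begin{lemma}\label{die}
Suppose $b^-(Z)\leq k$, and let $\psi$ be a coloring of $\pi_1(Z)$. Then $\psi$ kills all $\eta_i$, and $\psi\circ f$ is pulled back from a coloring $\psi_0$ of $\Gamma$ with $\rho(M,\psi)=\rho(M_0,\psi_0)$.
\end{lemma}

\begin{proof}
Each copy of the group of $J$ maps into the kernel of $H\to\Z$. This kernel is nilpotent, so the image is cyclic and (R3) applies. If some $\eta_i$ survived, (R2) and \eqref{large} would give $\rho(M,\psi)>2k$, contradicting (R1). Hence all $\rho_i$ vanish and $\psi_0$ factors through $\widehat\Gamma$. By Lemma~\ref{factor} it factors through $\Gamma$.
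\end{proof}

\begin{lemma}\label{signs}
If $b_2(Z)\leq k$, then $b^-(Z)=0$.
\end{lemma}

\begin{proof}
Let $\Lambda=\Q[t^{\pm1}]$. Dividing $\pi_1(Z)$ by the kernel of $\pi_1(Z)'\to H_1(Z;\Lambda)$ defines a rational coloring $\psi$, to which Lemma~\ref{die} applies. We claim that $\psi_0(z_l)\neq 1$ for some $l$.

Otherwise $\psi_0$ factors through a quotient of the trefoil group. Then
$$f_*\colon H_1(M;\Lambda')\to H_1(Z;\Lambda')$$
vanishes over the principal ideal domain $\Lambda'=\Lambda[(t^2-t+1)^{-1}]$, and the boundary map $H_2(Z,M;\Lambda')\to H_1(M;\Lambda')$ is onto. Poincar\'e duality and universal coefficients identify its restriction to the torsion submodule with $\mathrm{Ext}^1(f_*,\Lambda')=0$. By (R1), the rank of $H_2(Z,M;\Lambda')$ is $b_2(Z)$. So $H_1(M;\Lambda')$ is generated by $k$ elements. This is impossible, because the Baumslag--Solitar relations of $\Gamma$ provide a surjection from it onto $(\Lambda'/(pt-p+1))^{k+1}$.

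Lemma~\ref{positive}(b) and (R1) now give $-2b^+(Z)\leq\rho(M,\psi)<-2(k-1)$. Hence $b^+(Z)\geq k\geq b_2(Z)$.
\end{proof}

\begin{proposition}\label{extend}
Suppose $b^-(Z)=0$. For every $i$ there is a normal subgroup $U_i$ of $\pi_1(Z)$, of $p$-power index in $\pi_1(Z)'$, such that $q(f^{-1}(U_i))\subset D_i\Delta$.
\end{proposition}

\begin{proof}
Take $U_0=\pi_1(Z)'$, and assume that $U=U_i$ has been constructed. Put $V=f^{-1}(U)$. Let $\psi\colon\pi_1(Z)\to H=\pi_1(Z)/U$ be the corresponding finite coloring, and let $\psi_0$ be the coloring of $\Gamma$ given by Lemma~\ref{die}. Choose $e\geq 1$ such that $\psi_0(\mu^e)$ is central in $H$ and such that $\mu^e$ lies in the subgroup $D_i\Delta\times\langle\zeta\rangle$ of $B/R$, which has finite index.

The infinite cyclic subgroup $\langle\psi_0(\mu^e)\rangle$ has finite index in $H$. Its preimages define connected finite covers
$$Y\to Z,\qquad N\to M,\qquad Y_0\to Z_0,\qquad N_0\to M_0.$$
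Here $N$ is a component of $\partial Y$, and $N_0=\partial Y_0$. The fundamental group of each cover maps onto this cyclic subgroup. This provides coefficients in $\Lambda=\Q[t^{\pm1}]$, in the field $\Q(t)$, and in the ring $\Lambda_1$ of rational functions without a pole at $t=1$. Since the $\eta_j$ die in $H$, the manifold $N$ arises from $N_0$ by replacing solid tori by knot exteriors, and the coefficients are untwisted on these pieces.

The $L^2$-Betti numbers and the $L^2$-signature are multiplicative under finite covers. For an infinite cyclic group they are the Betti numbers over $\Q(t)$ and the average signature over $t\in S^1$. So (R1) shows that $N$ and $N_0$ are acyclic over $\Q(t)$ and that $H_1(Y;\Q(t))=0$. Lemmas~\ref{positive}(a) and~\ref{die} give $\rho(M,\psi)=0$, and hence
$$\sigma^{(2)}(Z,\psi)=\sigma(Z)=b_2(Z)=b_2^{(2)}(Z,\psi).$$
Thus the intersection form on $H_2(Y;\Q(t))$ is positive definite at almost every point of the circle. In particular, the square of any class in $H_2(Y;\Q(t))$ is non-negative on the circle, away from its poles.

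\smallskip
\noindent
\emph{Claim. If $\gamma\in V$ and $q(\gamma)\neq0$ in $H_1(D_i\Delta;\Q)$, then $\gamma\neq 0$ in $H_1(Y;\Lambda_1)$.}

\smallskip
The commutator subgroups of the inserted knot groups die in $H_1(V)$ and under $q$. So we may represent $\gamma$ by a framed knot in the common part of $N$ and $N_0$. Let $\lambda(t)\in\Q(t)$ be its twisted self-linking number. It is the same in $N$ and in $N_0$, because a 2-chain bounding $\gamma$ in $N_0$ is converted into one in $N$ by replacing meridian discs of the solid tori by Seifert surfaces.

For $m\in\Z$, attach a 2-handle along $\gamma$ with the framing increased by $m$. This gives cobordisms $W$ and $W_0$ starting from $N$ and $N_0$. Over $\Q(t)$, the second homology of each is generated by a class running once over the handle, with square $m+\lambda(t)$. Since $N$ and $N_0$ are acyclic, the intersection forms of $Y\cup W$ and $Y_0\cup W_0$ over $\Q(t)$ split as orthogonal sums of the forms of the two pieces.

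Consider first $Y_0\cup W_0$. The homomorphism $\Gamma\to B/R$ maps $\pi_1(Y_0)$ into $D_i\Delta\times\langle\zeta\rangle$. Projecting to the first factor shows that $\gamma\neq0$ in $H_1(Y_0;\Q)$. Hence $H_2(Y_0\cup W_0;\Q)=H_2(Y_0;\Q)$. The form on this space is the form of $Z_0$ for a permutation representation that factors through the image of $\psi_0$. So it is positive definite, by Lemmas~\ref{factor} and~\ref{positive}(a).

As there are no 3-handles, $H_2(Y_0\cup W_0;\Lambda_1)$ is a direct summand of the free module of 2-chains. A basis of it therefore specializes at $t=1$ to linearly independent rational cycles. Its Gram matrix is then positive definite at $t=1$, hence for all $t\in S^1$ near 1. It follows that $m+\lambda(t)>0$ in a punctured neighborhood of 1 in the circle. This holds for every integer $m$, so
$$\lambda(t)\longrightarrow+\infty\qquad\text{as $t\to 1$ in $S^1$}.$$

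Now suppose $\gamma=0$ in $H_1(Y;\Lambda_1)$. Then there is a class in $H_2(Y\cup W;\Lambda_1)$ running once over the handle. Its square lies in $\Lambda_1$, so it is bounded near $t=1$. By the orthogonal splitting, this square is the sum of $m+\lambda(t)$ and the square of a class in $H_2(Y;\Q(t))$, which is non-negative. So $\lambda(t)$ is bounded above near 1. This contradiction proves the claim.

\smallskip
It remains to define $U_{i+1}$. We have $H_1(Y;\Lambda)=H_1(U;\Q)$. Its localization $H_1(Y;\Lambda_1)$ is a finite-dimensional rational vector space on which $t-1$ is nilpotent. Let $A_V\subset A_U$ be the images of $V$ and $U$ in this space. The group $A_U$ is finitely generated over $\Z[t^{\pm1}]$ and is killed by a power of $t-1$, so it is free abelian of finite rank. Choose $s$ with $A_V\cap p^sA_U\subset pA_V$, and put
$$U_{i+1}=\ker\,(U\to A_U/p^sA_U).$$
This subgroup has $p$-power index in $U$. It is normal in $\pi_1(Z)$: since $\psi_0(\mu^e)$ is central in $H$, conjugation acts $\Lambda$-linearly on $H_1(U;\Q)$, and hence acts on the localization. By the claim, the map $V\to H_1(D_i\Delta;\Z)/\text{torsion}$ factors through $A_V$. An element of $f^{-1}(U_{i+1})$ maps into $pA_V$, so $q$ sends it into $D_{i+1}\Delta$.
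\end{proof}

Let $n\in S_1$ and suppose that $b^-(Z)=0$. By Lemma~\ref{die}, the curve $\eta_0$ lies in $f^{-1}(U_i)$ for every $i$. By Proposition~\ref{extend}, its image $q(\eta_0)=e_n$ lies in every $D_i\Delta$. This contradicts Proposition~\ref{group}(c). Hence $b^-(Z)>0$, and Lemma~\ref{signs} gives $b_2(Z)>k$. This completes the proof of Theorems~\ref{main} and~\ref{family}.

\section{Speculation on sliceness and the Gordian distance}

Three natural problems are not settled by Theorem~\ref{main}. The first is sliceness itself, the case $k=0$. Our $k$ is the length of a presentation that we have not made explicit, and each double point pays for one relation. To remove the double points one would need slice discs whose groups carry an unsolvable word problem in a way that colorings can detect. We do not know whether such discs exist, nor whether the theorem holds with $k=1$.

The second is the smooth category. The second part of Theorem~\ref{family} applies to smooth fillings as well, but the first part rests on~\cite{CFT}, and through it on Freedman's disc embedding theorem. The self-intersections of a long null-homotopy are absorbed in the same way that a Whitehead double is sliced, and we see no smooth substitute for this step.

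The third is the Gordian distance between two given knots. In our examples the slice knot at the end of the short path depends on the computation of the Turing machine, and no such freedom remains when both ends are fixed. It is therefore possible that the metric of $G$ is computable, even though the metric it induces on the topological concordance group is not.

\end{document}
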